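\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cV{\mathcal{V}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cD{\mathcal{D}}
\def\fr{\mathfrak{r}}
\def\Ve{V_{\rm eff}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Exponential stability and eventual fall\\ of a soliton in a potential well}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a soliton of the three dimensional nonlinear Schr\"odinger equation orbiting in a weak potential well. We prove that, if the nonlinearity vanishes at small amplitudes, then for an open and dense set of potentials the oscillations of the soliton eventually shrink to the order of its own radius. In particular, in a wide well the soliton falls to the bottom. No Fermi golden rule and no assumption on internal modes is needed. We also prove, under the usual spectral assumption and for any analytic or Gevrey nonlinearity, that the energy of the soliton, and its angular momentum in a central well, are stable over exponentially long times.
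\end{abstract}

\section{Introduction and statement of the main result}

A soliton of the nonlinear Schr\"odinger equation moves in a weak external potential like a Newtonian particle. However, it is coupled to a field which can carry energy to infinity, so one expects a trapped soliton to end up at the bottom of the well. This effect is invisible in perturbation theory. Bambusi and Maspero \cite{BM} proved that the mechanical energy of the soliton is almost conserved for times longer than any inverse power of the size of the potential. Bambusi, Fus\`e and Sansottera, after proving Nekhoroshev stability for the central force problem, indicated that their result keeps a soliton away from the bottom of a central well for the same times \cite[Remark 3.2]{BFS}. These works leave open whether the soliton orbits forever.

In this paper we prove that it does not, for a class of nonlinearities and for generic potentials. We also improve the polynomial stability times to exponential ones.

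Consider the equation
\begin{equation}\label{nls}
i\dot\psi=-\Delta\psi-F(\psi)+\epsilon V\psi\ ,\qquad F(\psi)=f'(|\psi|^2)\psi\ ,\qquad x\in\R^3\ ,
\end{equation}
with $V$ real and bounded. Our assumptions on $f$ are the following.
\begin{itemize}
\item[(H1)] $f\in C^\infty([0,\infty))$, $f(0)=f'(0)=0$, and there is $\nu<2$ such that $|f^{(k)}(s)|\le C(1+s)^{1+\nu-k}$ for $k\le3$.
\item[(H2)] For $\lambda$ near some $\lambda_0>0$, the equation $-\Delta\eta_\lambda+\lambda\eta_\lambda=F(\eta_\lambda)$ has a smooth family of positive radial Schwartz solutions, and $m(\lambda)=\frac12\|\eta_\lambda\|_{L^2}^2$ satisfies $m'(\lambda_0)>0$. Setting $\eta=\eta_{\lambda_0}$, the operator $-\Delta+\lambda_0-f'(\eta^2)-2\eta^2f''(\eta^2)$ has exactly one negative eigenvalue, and its kernel is spanned by the functions $\partial_j\eta$.
\item[(H3)] $\nu\le3/4$, and there is $s_0>0$ such that $f(s)=0$ for $s\le s_0$.
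\end{itemize}

\begin{remark}
Assumptions (H1) and (H2) are standard and ensure orbital stability. The special one is (H3). All three hold for $f'(s)=s^\nu\chi(s/s_0)$, where $0<\nu<2/3$, $\chi$ is smooth, $\chi=0$ on $[0,1]$, $\chi=1$ on $[2,\infty)$, and $s_0$ is small. Indeed (H2) holds for the pure power \cite{Wei,Kwo}, and persists by the implicit function theorem since the cutoff changes $DF$ by $O(s_0^\nu)$.
\end{remark}

Under (H3), we call \emph{radius of the soliton} the smallest $r_0$ such that $\eta(x)^2<s_0$ for $|x|>r_0$. For $\zeta=(\gamma,q,\lambda,p)$ put $\eta_\zeta(x)=e^{i\gamma+ip\cdot(x-q)}\eta_\lambda(x-q)$. We consider initial data with
\begin{equation}\label{data}
\inf_{\gamma,q}\|\psi_0-e^{i\gamma}\eta(\cdot-q)\|_{H^1}\le M\sqrt\epsilon\ .
\end{equation}
The corresponding solutions are global and have the form
\begin{equation}\label{dec}
\psi(t)=e^{i\lambda_0t}\bigl(\eta_{\zeta(t)}+v(t)\bigr)\ ,\qquad\|v(t)\|_{H^1}\le C\sqrt\epsilon
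\end{equation}
(see Lemma \ref{coord}). Over times of order $\epsilon^{-1/2}$, the centre $q$ and the momentum $p$ follow the Hamiltonian
\begin{equation*}
E=|p|^2+\epsilon\Ve(q)\ ,\qquad\Ve(q)=\frac1{2m_0}\int V(x)\eta(x-q)^2dx\ ,\qquad m_0=m(\lambda_0)\ .
\end{equation*}
We measure the oscillation of $q$ on a time interval $I$ by
$$
\osc(q;I)^2=\min_{\bar q\in\R^3}\frac1{|I|}\int_I|q(t)-\bar q|^2dt\ .
$$
Let $B_R$ be the ball of radius $R$ centred at the origin, and let $\cV$ be the closure of $C_c^\infty(\R^3;\R)$ in $H^1\cap W^{1,\infty}$. Given $R$ and $M$, we say that $V\in C_c^\infty$ is \emph{admissible} if $\|V\|_\cV\le M$ and $V$ coincides on $B_R$ with an entire function which is bounded by $M$ on the real ball $B_{AR}$. Here $A$ is the absolute constant of Lemma \ref{radius}. For example, a polynomial trap, cut off outside $B_R$, is admissible for $M$ large.

\begin{theorem}\label{main}
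Assume (H1)--(H3) and fix $r>r_0$, $R>2r$ and $M>0$. There exists $\epsilon_*>0$ with the following property. If $0<\epsilon<\epsilon_*$ and $V$ is admissible, then every solution of \eqref{nls} which fulfils \eqref{data} and $|q(t)|\le R-2r$ for $t\ge0$ satisfies
\begin{equation}\label{fall}
\limsup_{t\to\infty}\ \osc(q;[t,t+T])^2\le10\,r^2
\end{equation}
for every $T>0$.
\end{theorem}

The bound depends neither on the size of the well nor on the initial orbit. The conclusion is also stable under perturbations of the equation. Define the distance between $(f_1,V_1)$ and $(f,V)$ as $\sup_{z\ne0}|z|^{-3/2}|DF_1(z)-DF(z)|+\|V_1-V\|_\cV$.

\begin{theorem}\label{generic}
In the setting of Theorem \ref{main}, fix $\epsilon<\epsilon_*$ and $T>0$. If $V$ is admissible, the conclusion for this $T$ remains true for all $(f_1,V_1)$ close enough to $(f,V)$. In particular, for the given $f$, it holds for all potentials in an open and dense subset of the ball $\|V\|_\cV<M$.
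\end{theorem}

For a well of width $1/h\gg r_0$ we obtain the fall to the bottom.

\begin{corollary}\label{well}
Assume (H1)--(H3). Let $U\in C_c^\infty(\R^3)$ and $e<0$. Suppose that $\{U\le e\}$ contains exactly one critical point of $U$, which is the origin and is nondegenerate. There exist $C_*,\delta>0$ such that, for $h$ small and $0<\epsilon<\epsilon_*(h)$, the following holds for all $V$ in an open and dense subset of the ball $\|V-U(h\,\cdot)\|_\cV<h^2$. If
$$
|p_0|^2+\epsilon U(hq_0)\le\epsilon e\ ,\qquad\|\psi_0-e^{ip_0\cdot x}\eta(\cdot-q_0)\|_{H^1}\le\delta\sqrt\epsilon\ ,
$$
then
$$
\limsup_{t\to\infty}|q(t)|\le C_*\ ,\qquad\limsup_{t\to\infty}|p(t)|\le C_*h\sqrt\epsilon\ .
$$
One can take $V=U(h\,\cdot)$ if $U$ coincides with an entire function on a ball $B_{R_0}\supset\{U\le e\}$.
\end{corollary}

For instance, a soliton launched on a circular orbit of radius of order $1/h$ in a central well loses all but a fraction $O(h^2)$ of its angular momentum. On the other hand, Theorem \ref{nek} below shows that, for Gevrey $f$ and under the spectral assumption of \cite{BM}, such a loss takes a time at least $\exp(c\epsilon^{-a})$, with $a=1/2$ for analytic $f$.

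\begin{remark}
We do not prove convergence to a standing wave: oscillations of the size of the soliton are not excluded. We give no upper bound on the time of the fall. The neighbourhood in Theorem \ref{generic} contains nonlinearities which do not vanish near zero, but it depends on $\epsilon$ and is not explicit, so pure powers are not covered.
\end{remark}

Let us compare these results with earlier ones. Newton's law for solitons has been justified over long but finite times in several settings, see \cite{FGJS,BM} and the references therein. Gang and Sigal \cite{GS} proved relaxation to the bottom of a well for data close to the soliton at rest, assuming the Fermi golden rule. Their result is stronger in that it gives convergence, but it is local. Here the initial orbit is an arbitrary bound orbit, and no radiation coefficient is computed or assumed to be nonzero. Relaxation from arbitrary data is known for model systems: a rigid particle coupled to a wave field, under a Wiener condition \cite{KSK}, and a field with a point nonlinearity \cite{KK}. To our knowledge, it was not known for any equation of the form \eqref{nls} with a moving soliton.

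\medskip
The proof has three steps. First we pass to the limit $t\to\infty$. The limit solutions neither emit nor receive radiation; this step follows Tao \cite{Tao}. Assumption (H3) makes their nonlinear term a source supported in a ball which moves with the soliton.

Second, we show that outside the well such a solution contains only negative energies, as in \cite{KK}. Therefore suitable moments of the source extend to bounded holomorphic functions of time in the upper half plane.

The third step is the new one. We take moments against solutions of the linear equation which grow like $e^{\tau(x_1+ix_2)}$, as in the inverse problem \cite{SU}, but which are holomorphic in $\tau$ and compactly supported in time. We then let $\tau$ itself be a holomorphic function of time. Jensen's inequality shows that both $q_1+iq_2$ and $q_1-iq_2$ are close to boundary values of holomorphic functions, so they cannot oscillate much. The duality used here is that of Nehari's theorem \cite{Gar}.

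\section{Soliton coordinates and limit solutions}

When dealing with the Hamiltonian structure we identify $\C$ with $\R^2$ and put $\langle u,v\rangle=\re\int\bar uv$, $J=-i$ and $\Omega(u,v)=\langle u,Jv\rangle$. Define
$$
K_0(u)=\frac12\int|\nabla u|^2+\lambda_0|u|^2-f(|u|^2)\ ,\qquad K(u)=K_0(u)+\frac\epsilon2\int V|u|^2\ .
$$
Then $e^{-i\lambda_0t}\psi$ solves $\dot u=J\nabla K(u)$, and $\Omega(J\nabla K,\cdot)=dK$. We write $\zeta=(\vartheta,b)$ with $\vartheta=(\gamma,q)$ and $b=(\lambda-\lambda_0,p)$, and we put $T_\vartheta u=e^{i\gamma}u(\cdot-q)$. Derivatives in $\zeta$ are denoted by $D$ or $\partial_j$. A direct computation gives
\begin{equation}\label{free}
J\nabla K_0(\eta_\zeta)=D\eta_\zeta Y^0\ ,\qquad Y^0_\gamma=\lambda-\lambda_0+|p|^2\ ,\quad Y^0_q=2p\ ,\quad Y^0_b=0\ .
\end{equation}
The letters $C,c$ denote positive constants independent of $\epsilon$ and of time.

\begin{lemma}\label{coord}
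Assume (H1), (H2), $\|V\|_\infty\le M$ and \eqref{data}. For $\epsilon$ small the solution is global and has the form \eqref{dec}, with $\zeta$ of class $C^1$ and $\Omega(\partial_j\eta_\zeta,v)=0$ for all $j$. Moreover:
\begin{itemize}
\item[(i)] $|b|+|\dot\zeta|\le C\sqrt\epsilon$ and $|\lambda(t)-\lambda(0)|\le C\epsilon$;
\item[(ii)] $E(t)\le E(0)+C\|v(0)\|_{H^1}^2+C\epsilon^{3/2}$;
\item[(iii)] if also $\|\nabla V\|_\infty\le M$, then $\dot q=2p+O(\epsilon)$ and
$$
p(t)-p(t_0)=-\epsilon\int_{t_0}^t\nabla\Ve(q(s))\,ds+O(\epsilon+\epsilon^{3/2}|t-t_0|)\ .
$$
\end{itemize}
The same holds, with the same family $\eta_\zeta$, for any equation $(f_1,V_1)$ at distance at most $\epsilon^2$ from $(f,V)$.
\end{lemma}

\begin{definition}
Let $S\in L^\infty(\R;L^1(\R^3))$. We say that $u$ is \emph{nonradiating with source $S$} if, for all $t$,
\begin{equation}\label{nonrad}
u(t)=i\int_{-\infty}^te^{i(t-s)\Delta}S(s)\,ds=-i\int_t^{\infty}e^{i(t-s)\Delta}S(s)\,ds
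\end{equation}
as tempered distributions. In this case $i\dot u+\Delta u=-S$.

A \emph{limit motion} of \eqref{nls} is a pair $(u,q)$ such that $u$ is nonradiating with source $S(u)=F(u)-\epsilon Vu$, and
\begin{equation}\label{close}
\|u(t)-e^{i\lambda_0t+i\gamma(t)}\eta(\cdot-q(t))\|_{H^1}\le C_0\sqrt\epsilon\qquad\forall t\in\R\ ,
\end{equation}
where $\gamma$ and $q$ are Lipschitz with constant $C_0\sqrt\epsilon$.
\end{definition}

The constant $C_0$ is fixed by Lemma \ref{coord}. Note that (H1) and (H3) imply $|DF(z)|\le C|z|^{3/2}$.

\begin{lemma}\label{limit}
Assume $|DF(z)|\le C|z|^{3/2}$ and $V\in\cV$.
\begin{itemize}
\item[(i)] Let $\psi$ be as in Lemma \ref{coord}, with $q$ bounded for $t\ge0$, and let $t_n\to\infty$. A subsequence of $q(t_n+\cdot)$ converges locally uniformly to the centre of a limit motion.
\item[(ii)] Let $(u_n,q_n)$ be limit motions of equations $(f_n,V_n)\to(f,V)$, with $q_n(0)$ bounded. A subsequence of $q_n$ converges locally uniformly to the centre of a limit motion of $(f,V)$.
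\item[(iii)] For a limit motion, $u(t)$ is bounded in $C^{1/4}(\R^3)$, uniformly in $t$, in $\epsilon\le1$ and in $\|V\|_\cV\le M$.
\end{itemize}
\end{lemma}

Both lemmas are proved in Section \ref{s.lemmas}.

\section{Statement of the rigidity result and of a Nekhoroshev type result}

The main technical result concerns the linear equation and involves no small parameter. For a bounded function $G$ on $\R\times B_R$, for $a\in C_c^\infty(\R)$, and for a family of functions $\theta(\omega,\cdot)$ on $B_R$ depending smoothly on $\omega$, put
\begin{equation}\label{moment}
\Lambda(a,\theta)=\int_\R\int_{B_R}\Bigl(\int a(\omega)e^{i\omega s}\theta(\omega,x)\,d\omega\Bigr)G(s,x)\,dx\,ds\ .
\end{equation}
Two integrations by parts in $\omega$ show that $\Lambda$ is continuous with respect to $\theta\in C^2(\supp a;L^2(B_R))$.

\begin{theorem}\label{rigid}
Let $W\in C_c^\infty(\R^3)$ coincide on $B_R$ with an entire function $\widetilde W$. Let $u$ and $G$ be bounded functions on $\R\times\R^3$, with $u$ nonradiating with source $G-Wu$. Suppose that there are $r>0$ and a continuous curve $q$, with $|q|\le R-2r$, such that
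\begin{equation}\label{tube}
G(s,x)=0\quad\text{whenever }|s-t|\le1\text{ and }|x-q(t)|\ge r\ .
\end{equation}
Then at least one of the following holds.
\begin{itemize}
\item[(1)] $\osc(q;I)^2\le3\pi r^2$ for every bounded interval $I$.
\item[(2)] $\Lambda(a,\theta)=0$ for every $a\in C_c^\infty(\R)$ and every family of solutions of $(\Delta+\omega-\widetilde W)\theta=0$ in $B_{AR}$ which is holomorphic in $\omega$ near $\supp a$, with values in $L^\infty(B_{AR})$.
\end{itemize}
\end{theorem}

\begin{remark}
Alternative (2) cannot be omitted: any function $u$ supported in a thin tube around an arbitrary curve is the field of a source which is invisible from outside. The theorem says that a visible source which does not radiate cannot move by much more than its own size. Radiationless motions of extended charges have a long history in classical electrodynamics, see \cite{Goe}.
\end{remark}

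We turn to the stability time. Here (H3) is replaced by the spectral assumption used in \cite{BM}:
\begin{itemize}
\item[(H4)] Zero is the only eigenvalue of $JK_0''(\eta)$, and this operator has no resonances in its essential spectrum.
\end{itemize}
We say that $f$ is Gevrey of order $\alpha\ge1$ if $|f^{(k)}|\le C^{k+1}k!^\alpha$ on each bounded interval. The case $\alpha=1$ is the analytic one, while $\alpha>1$ is compatible with (H3).

\begin{theorem}\label{nek}
Assume (H1), (H2) and (H4). Let $f$ be Gevrey of order $\alpha$, let $V\in L^\infty\cap L^{3/2}$ and fix $M$. For $\epsilon$ small, every solution fulfilling \eqref{data} satisfies
$$
|E(t)-E(0)|\le C\epsilon^{3/2}\qquad\text{for }|t|\le\exp\bigl(c\,\epsilon^{-1/(2\alpha)}\bigr)\ .
$$
If $V$ is central, then for the same times
$$
|q(t)\wedge p(t)-q(0)\wedge p(0)|\le C\epsilon\sup_{|s|\le|t|}(1+|q(s)|)\ .
$$
\end{theorem}

\begin{remark}
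The natural sizes of $E$ and of $q\wedge p$ are $\epsilon$ and $\sqrt\epsilon$. If $E(0)\le\epsilon e$ with $e<0$, then $q$ stays bounded for the above times, because $\Ve$ vanishes at infinity. For Gevrey $f$, Theorem \ref{nek} thus extends the main estimate of \cite{BM} from polynomial to exponential times, and from Schwartz potentials to potentials with no regularity at all. It also proves the statement outlined in \cite[Remark 3.2]{BFS}, with no exceptional set of initial data. As in \cite{BM}, we do not verify (H4) for a specific $f$.
\end{remark}

\section{Proof of Lemmas \ref{coord} and \ref{limit}}\label{s.lemmas}

We start with a computation which will be used twice. Let $\Psi(\zeta)$ be a $C^2$ family in $H^2$, let $Y(\zeta)$ be a $C^1$ vector field, and put $\cR=J\nabla K(\Psi)-D\Psi\,Y$. Suppose that
$$
e^{-i\lambda_0t}\psi=\Psi(\zeta)+\phi\ ,\qquad\Omega(\partial_j\Psi,\phi)=0\quad\forall j\ .
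$$
With $\beta=\dot\zeta-Y(\zeta)$ and $\cQ=F(\Psi)+DF(\Psi)\phi-F(\Psi+\phi)$, we have
\begin{equation}\label{phi}
\dot\phi=JK''(\Psi)\phi+J\cQ+\cR-D\Psi\,\beta\ .
\end{equation}
Differentiate the orthogonality conditions in time, and use
$$
\Omega(\partial_j\Psi,JK''\phi)=-\Omega(JK''\partial_j\Psi,\phi)\ ,\qquad JK''\partial_j\Psi=\partial_j\cR+D\partial_j\Psi\,Y+D\Psi\,\partial_jY\ .
$$
This gives
\begin{equation}\label{mod}
\sum_k\bigl[\Omega(\partial_j\Psi,\partial_k\Psi)-\Omega(\partial_j\partial_k\Psi,\phi)\bigr]\beta_k=\Omega(\partial_j\Psi,\cR+J\cQ)-\Omega(\partial_j\cR,\phi)\ .
\end{equation}
By (H1), $|\cQ|\le C(|\Psi||\phi|^2+|\phi|^3+|\phi|^5)$. For $\|\phi\|_{H^1}\le1$, H\"older's inequality yields
\begin{equation}\label{Q}
|\Omega(\partial_j\Psi,J\cQ)|\le C\|\phi\|_{L^6}^2\ ,\qquad\|\cQ\|_{L^{6/5}}\le C\|\phi\|_{H^1}\|\phi\|_{L^6}\ .
\end{equation}
For $\Psi=\eta_\zeta$ one has $\frac12\Omega(\eta_\zeta,d\eta_\zeta)=m(\lambda)(d\gamma-p\cdot dq)$. The matrix $\Omega(\partial_j\eta_\zeta,\partial_k\eta_\zeta)$ is that of the differential of this form, so it is invertible by (H2).

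\medskip\noindent{\it Proof of Lemma \ref{coord}.} The Cauchy problem is locally well posed in $H^1$ and conserves mass and energy \cite[Chapter 4]{Caz}. As long as the solution stays near the solitons, the implicit function theorem gives \eqref{dec} with the orthogonality conditions. These conditions and \eqref{free} give
\begin{align}
\tfrac12\|\psi\|_{L^2}^2&=m(\lambda)+\tfrac12\|v\|_{L^2}^2\ ,\nonumber\\
K(\psi)&=K(\eta_\zeta)+\tfrac12\langle K_0''(\eta_\zeta)v,v\rangle+O(\epsilon\|v\|_{H^1}+\|v\|_{H^1}^3)\ ,\nonumber\\
K(\eta_\zeta)&=K_0(\eta_\lambda)+m(\lambda)|p|^2+\frac\epsilon2\int V(x)\eta_\lambda(x-q)^2dx\ .\label{Keta}
\end{align}
Furthermore $\frac d{d\lambda}K_0(\eta_\lambda)=(\lambda_0-\lambda)m'(\lambda)$. Under (H2) and the orthogonality conditions, $\langle K_0''(\eta_\zeta)v,v\rangle\ge c\|v\|_{H^1}^2$ for small $b$ \cite{Wei,FGJS}.

Conservation of mass gives $|\lambda-\lambda_0|\le C(\sqrt\epsilon+\|v\|_{H^1}^2)$. Conservation of $K$ then gives $|p|^2+\|v\|_{H^1}^2\le C(\epsilon+\|v\|_{H^1}^3)$. By continuity, $|b|+\|v\|_{H^1}\le C\sqrt\epsilon$ for all times. Inserting this back we get $|\lambda(t)-\lambda(0)|\le C\epsilon$. Hence $K_0(\eta_\lambda)$ varies by $O(\epsilon^{3/2})$, and (ii) follows.

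Formula \eqref{mod}, with $\Psi=\eta_\zeta$, $Y=Y^0$ and $\cR=\epsilon JV\eta_\zeta$, gives $\dot\zeta=Y^0+O(\epsilon)$. The total momentum $\Pi=\frac12\langle\psi,-i\nabla\psi\rangle$ equals $m_0p+O(\epsilon)$ and satisfies
$$
\dot\Pi=-\frac\epsilon2\int\nabla V|\psi|^2=-\epsilon m_0\nabla\Ve(q)+O(\epsilon^{3/2})\ .
$$
This proves (i) and (iii). Passing to $(f_1,V_1)$ changes $K$, $\dot\Pi$ and the right hand side of \eqref{mod} by $O(\epsilon^2)$, which does not affect the argument. \qed

\medskip\noindent{\it Proof of Lemma \ref{limit}.} The assumptions and Sobolev's inequality show that $S(u)$ is bounded in $W^{1,1}\cap W^{1,4/3}$ when $u$ is bounded in $H^1$. For a Schwartz function $\varphi$ one has $\|e^{is\Delta}\varphi\|_\infty\le C\langle s\rangle^{-3/2}$. Hence $e^{-it\Delta}\psi(t)$ has a weak $L^2$ limit $\psi_+$ as $t\to\infty$, and
\begin{equation}\label{duh}
\psi(t)=e^{it\Delta}\psi_0+i\int_0^te^{i(t-s)\Delta}S(\psi)\,ds=e^{it\Delta}\psi_+-i\int_t^\infty e^{i(t-s)\Delta}S(\psi)\,ds\ .
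\end{equation}
The functions $\psi(t_n+\cdot)$ are bounded in $H^1$ and equi-Lipschitz in $H^{-1}$. Along a subsequence, for every $t$, they converge to some $u(t)$ weakly in $H^1$ and strongly in $L^{5/2}_{\rm loc}$. We may also assume that the parameters, and the phases $e^{i\lambda_0t_n}$, converge. This gives \eqref{close}.

The sources converge in $L^1_{\rm loc}$ and are bounded in $L^1$. Test \eqref{duh} at time $t_n+t$ against $\varphi$. The free waves tend weakly to zero and the integrals converge by dominated convergence, so we obtain \eqref{nonrad}. This proves (i). The same passage to the limit, made in \eqref{nonrad}, proves (ii).

For (iii), split the first integral in \eqref{nonrad} at $t-s=1$. The operator $e^{is\Delta}$ maps $W^{1,4/3}$ to $W^{1,4}$ with norm $O(s^{-3/4})$, and $W^{1,1}$ to $W^{1,\infty}$ with norm $O(s^{-3/2})$. Thus $u(t)$ is bounded in $W^{1,4}+W^{1,\infty}\subset C^{1/4}$. \qed

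\section{Proof of Theorem \ref{rigid}}

We denote by $a(i\partial_t)$ the convolution in time which multiplies $e^{-i\omega t}$ by $a(\omega)$. Note that $G$ is supported in $\R\times\overline B_{R-r}$.

\subsection{Positive energies}

\begin{lemma}\label{pos}
Let $a\in C_c^\infty((0,\infty))$, and let $\theta(\omega,\cdot)$ be a smooth family of solutions of $(\Delta+\omega-W)\theta=0$ in $B_R$. Then $\Lambda(a,\theta)=0$.
\end{lemma}

\begin{proof}
Choose $a_1\in C_c^\infty((0,\infty))$ equal to $1$ on $\supp a$, and put $u_1=a_1(i\partial_t)u$. We claim that $u_1=0$ for $|x|>R-r$.

Let $B'$ be a ball centred at the origin which contains $B_R$ and $\supp W$. The source $S=G-Wu$ is bounded and supported in $B'$. Take $\varphi\in C_c^\infty(\R^3\setminus\overline{B'})$. By the first formula in \eqref{nonrad},
$$
\int\varphi\,u_1(t)\,dx=\frac1{2\pi}\int_\R\int_{B'}\Bigl(\int a_1(\omega)e^{-i\omega(t-s)}\theta_1(\omega,y)\,d\omega\Bigr)S(s,y)\,dy\,ds\ ,
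$$
where $\theta_1=(-\Delta-\omega-i0)^{-1}\varphi$. This function is smooth in $(\omega,y)$ and solves $(\Delta+\omega)\theta_1=0$ in $B'$. Its expansion in spherical harmonics is
$$
\theta_1=\sum_{\ell,m}c_{\ell m}(\omega)\,j_\ell(\sqrt\omega|y|)\,Y_{\ell m}\ ,
$$
with $j_\ell$ the spherical Bessel functions and $c_{\ell m}$ smooth. It converges in $C^2(\supp a_1;L^2(B'))$, so we can integrate term by term.

For a single term the inner integral equals $e^{i(t-s)\Delta}\varphi_{\ell m}$, where $\varphi_{\ell m}$ has Fourier transform in $C_c^\infty(\R^3\setminus\{0\})$. Its contribution vanishes, because \eqref{nonrad} says that $\int_\R e^{i(t-s)\Delta}S(s)\,ds=0$. Hence $u_1=0$ outside $B'$.

Now regard $u_1$ as a function of $x$ with values in the Hilbert space $L^2(\R,\langle t\rangle^{-2}dt)$. On $u_1$ the operator $i\partial_t$ acts as a convolution with a Schwartz function, which is bounded on this space. Therefore $\|\Delta u_1(x)\|\le C\|u_1(x)\|$ for $|x|>R-r$. Unique continuation for this inequality follows from the $L^2$ Carleman estimates for the Laplacian \cite[Section 17.2]{Hor}. These extend to Hilbert space valued functions by summing over a basis. The claim follows.

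Finally, $\Lambda(a,\theta)$ does not change if $G$ is replaced by
$$
a_1(i\partial_t)G=-(i\partial_t+\Delta-W)u_1\ .
$$
The function $e^{i\omega s}\theta(\omega,x)$ solves the transposed equation, and $u_1$ has compact support in $B_R$. An integration by parts concludes the proof.
\end{proof}

\subsection{A holomorphic family of growing solutions}

Put $w=x_1\pm ix_2$, with either sign.

\begin{lemma}\label{cgo}
Let $P=P_0(x_1,x_2)+x_3P_1(x_1,x_2)$ be a polynomial. There are solutions $\theta^P_\tau(\omega,x)$ of $(\Delta+\omega-\widetilde W)\theta=0$ in $B_R$, entire in $(\tau,\omega)\in\C^2$, such that for every $\delta>0$
\begin{equation}\label{growth}
|\theta^P_\tau(\omega,x)|\le C_\delta\exp\bigl(\re(\tau w)+\delta|\tau|+2R|\omega|^{1/2}\bigr)\ .
\end{equation}
The function $\theta^P_0$ is analytic in $x$ and has the same Cauchy data as $P$ on $\{x_3=0\}$. Locally uniformly in $\omega$, it is bounded by $C\sup|P|$, where the supremum is over the complex polydisc of radius $6R$.
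\end{lemma}

\begin{proof}
Since $\nabla w\cdot\nabla w=0$, the function $e^{\tau w}\Upsilon$ is a solution if $\partial_3^2\Upsilon=-\mathcal A\Upsilon$, where
$$
\mathcal A=\partial_1^2+\partial_2^2+2\tau(\partial_1\pm i\partial_2)+\omega-\widetilde W\ .
$$
We take $\Upsilon=\sum_n\Upsilon_n$, with $\Upsilon_0=P$ and
$$
\Upsilon_n(x)=-\int_0^{x_3}(x_3-y)\,(\mathcal A\Upsilon_{n-1})(x_1,x_2,y)\,dy\ .
$$
Let $\varrho\ge5R$. Let $M_\varrho$ and $N_\varrho$ be the suprema of $|\widetilde W|$ and $|P|$ on the complex polydisc of radius $R+\varrho$. To estimate $\Upsilon_n$, apply Cauchy's inequalities $n$ times, reducing the radius in $(x_1,x_2)$ by $\varrho/n$ each time. On the polydisc of radius $R$ this gives
$$
|\Upsilon_n|\le N_\varrho\frac{R^{2n}}{(2n)!}\Bigl(\frac{4n^2}{\varrho^2}+\frac{4n|\tau|}\varrho+|\omega|+M_\varrho\Bigr)^n\ .
$$
We use $(x+y+z)^n\le3^n(x^n+y^n+z^n)$, $n^{2n}\le2^n(2n)!$ and $n^nn!\le(2n)!$ to obtain
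$$
\sum_n|\Upsilon_n|\le N_\varrho\Bigl[\sum_n\Bigl(\frac{24R^2}{\varrho^2}\Bigr)^n+e^{12R^2|\tau|/\varrho}+\cosh\Bigl(R\sqrt{3(|\omega|+M_\varrho)}\Bigr)\Bigr]\ .
$$
The series $\Upsilon$ does not depend on $\varrho$. Taking $\varrho$ large gives \eqref{growth}, and $\varrho=5R$ gives the last statement.
\end{proof}

The next lemma is the usual analytic regularity, with a radius that does not depend on the size of the potential.

\begin{lemma}\label{radius}
There is an absolute constant $A$ with the following property. If $Q$ is entire and $\theta$ is a bounded solution of $\Delta\theta=Q\theta$ in $B_{AR}$, then $\theta$ extends holomorphically to the polydisc of radius $7R$. The extension is bounded by $C\sup_{B_{AR}}|\theta|$, with $C$ uniform for $Q$ in bounded sets of entire functions.
\end{lemma}

\begin{proof}
Put $L=AR$ and choose $M_1$ such that $|\partial^\mu Q|\le M_1\mu!L^{-|\mu|}$ on $B_L$. Let
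$$
d_n=\max_{|\mu|=n}\sup_{x\in B_L}(L-|x|)^n|\partial^\mu\theta(x)|/n!\ .
$$
On a ball $B(x,\delta)$ one has $|\nabla v(x)|\le C_1(\delta^{-1}\sup|v|+\delta\sup|\Delta v|)$, with $C_1\ge1$ absolute. Apply this to $v=\partial^\mu\theta$ with $\delta=(L-|x|)/(n+1)$. By the Leibniz rule and $(1+1/n)^n\le3$,
$$
d_{n+1}\le3C_1\Bigl(d_n+\frac{M_1L^2}{(n+1)^2}\sum_{k\le n}d_k\Bigr)\le3C_1\Bigl(1+\frac{M_1L^2}{n+1}\Bigr)\max_{k\le n}d_k\ .
$$
Hence $d_n\le C(4C_1)^nd_0$. The Taylor series at the origin thus converges for $\sum|z_j|<L/(4C_1)$, and $A=100C_1$ suffices.
\end{proof}

\subsection{The Hardy space argument}

Suppose that alternative (2) fails, so that $\Lambda(a,\theta)\ne0$ for some $a$ and $\theta$. By Lemma \ref{radius} we can expand the Cauchy data of $\theta$ on $\{x_3=0\}$ in monomials. The coefficient $c_P(\omega)$ of a monomial $P$ is holomorphic near $\supp a$ and is $O((7R)^{-\deg P})$. By Lemma \ref{cgo} and uniqueness for the analytic Cauchy problem, $\theta=\sum_Pc_P\theta^P_0$ on $B_R$. The convergence is uniform for $\omega$ in a complex neighbourhood of $\supp a$. So we can fix a monomial $P$ with
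\begin{equation}\label{nonzero}
\Lambda(ac_P,\theta^P_0)\ne0\ .
\end{equation}

Let $\chi\ge0$, $\chi\not\equiv0$, be a Gevrey function of order $3/2$, supported in an interval around $0$ so short that it lies in $[-1,1]$ and that $\hat\chi\neq0$ on $\supp a$. Then $|\hat\chi(\omega)|\le C\exp(|\im\omega|-c|\omega|^{2/3})$ on $\C$. Define
$$
\Theta_\tau(s,x)=\int\hat\chi(\omega)e^{i\omega s}\theta^P_\tau(\omega,x)\,d\omega\ ,\qquad g(t,\tau)=\iint\Theta_\tau(s-t,x)G(s,x)\,dx\,ds\ .
$$
By \eqref{growth} and the Paley--Wiener theorem, $\Theta_\tau$ vanishes for $|s|>1$, and $|\Theta_\tau|\le C_\delta e^{\re(\tau w)+\delta|\tau|}$. Put $z(t)=q_1(t)\pm iq_2(t)$. Then \eqref{tube} gives
\begin{equation}\label{gbound}
|g(t,\tau)|\le C_\delta\exp\bigl(\re(\tau z(t))+(r+\delta)|\tau|\bigr)\ ,\qquad t\in\R\ ,\ \tau\in\C\ .
\end{equation}
For every $a_2\in C_c^\infty(\R)$ we have
$$
[a_2(i\partial_t)g](t,\tau)=\Lambda(e^{-i\omega t}a_2\hat\chi,\theta^P_\tau)\ .
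$$
By \eqref{nonzero} it follows that $g(\cdot,0)\not\equiv0$. By Lemma \ref{pos} it follows that $g(\cdot,\tau)$ contains only exponentials $e^{-i\omega t}$ with $\omega\le0$. Being bounded, it belongs to the Hardy space $H^\infty$ of the upper half plane \cite[Chapter II]{Gar}. So $g=\sum_ng_n(t)\tau^n$ with $g_n\in H^\infty$, $g_0\not\equiv0$ and $\|g_n\|_\infty^{1/n}\to0$.

Take $t_0$ in the upper half plane with $g_0(t_0)\ne0$, and let $d\mathbb P$ be the Poisson measure of $t_0$ on $\R$. The integer powers of $\mathsf b(t)=(t-t_0)/(t-\bar t_0)$ form an orthonormal basis of $L^2(d\mathbb P)$. Let $\tau(t)=\sum_{k\ge1}\tau_k\mathsf b(t)^k$ be a finite sum. For $N>0$ the function $g(t,N\tau(t))$ belongs to $H^\infty$, and it equals $g_0(t_0)$ at $t_0$. Jensen's inequality and \eqref{gbound} give
$$
\log|g_0(t_0)|\le\log C_\delta+N\int\bigl[\re(\tau z)+(r+\delta)|\tau|\bigr]\,d\mathbb P\ .
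$$
Let $N\to\infty$ and then $\delta\to0$. Writing $z=\sum_{k\in\mathbb Z}z_k\mathsf b^k$, we find
$$
-\re\sum_{k\ge1}\tau_kz_{-k}\le r\int|\tau|\,d\mathbb P\le r\Bigl(\sum_{k\ge1}|\tau_k|^2\Bigr)^{1/2}\ .
$$
Since the $\tau_k$ are arbitrary, $\sum_{k\ge1}|z_{-k}|^2\le r^2$. The zeros of $g_0$ are isolated, so by continuity this holds for every $t_0$.

The opposite sign in $w$ replaces $z$ by $\bar z$ and gives $\sum_{k\ge1}|z_k|^2\le r^2$. Therefore $\int|z-z_0|^2d\mathbb P\le2r^2$. The same argument applies to the other two coordinate planes. Adding the three inequalities we get
$$
\int|q-\bar q|^2\,d\mathbb P\le3r^2\ ,\qquad\bar q=\int q\,d\mathbb P\ .
$$
Given $I$, choose $t_0$ above its midpoint at height $|I|/2$. The density of $\mathbb P$ is then at least $1/(\pi|I|)$ on $I$, and alternative (1) follows. \qed

\section{Proof of Theorems \ref{main} and \ref{generic} and of Corollary \ref{well}}

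\begin{lemma}\label{motion}
In the setting of Theorem \ref{main}, for $\epsilon<\epsilon_*$, every limit motion with $|q|\le R-2r$ satisfies $\osc(q;I)^2\le3\pi r^2$ for every $I$.
\end{lemma}

\begin{proof}
The difference in \eqref{close} is $O(\sqrt\epsilon)$ in $L^2$, and it is bounded in $C^{1/4}$ by Lemma \ref{limit}. So it tends to zero in $L^\infty$ as $\epsilon\to0$. Since $r>r_0$ and $|\dot q|\le C_0\sqrt\epsilon$, assumption (H3) shows that $G=F(u)$ satisfies \eqref{tube} for small $\epsilon$. Thus Theorem \ref{rigid} applies with $W=\epsilon V$, and we only have to exclude alternative (2).

Fix $a\in C_c^\infty((-\infty,0))$ with $a(-\lambda_0)=1$. Let $\theta(\omega,\cdot)$ solve $(\Delta+\omega-\widetilde W)\theta=0$ in $B_{AR}$, with boundary values $e^{\sqrt{-\omega}\,x_3}$. We have $|\widetilde W|\le\epsilon M$ on $B_{AR}$. Hence, for small $\epsilon$, $\theta$ is holomorphic in $\omega$ near $\supp a$, and $\theta=e^{\sqrt{-\omega}\,x_3}+O(\epsilon)$ in $H^2(B_{AR})$. In particular the inner integral in \eqref{moment} is $O(\langle s\rangle^{-2})$, uniformly in $\epsilon$.

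The function $G(s)$ is bounded in $L^2$, and by \eqref{close}
$$
\|G(s)-e^{i\lambda_0s+i\gamma(0)}F(\eta)(\cdot-q(0))\|_{L^2}\le C\sqrt\epsilon\,\langle s\rangle\ .
$$
Put $\kappa=\sqrt{\lambda_0}$. As $\epsilon\to0$ we obtain, uniformly over admissible $V$ and over limit motions,
$$
\Lambda(a,\theta)=2\pi e^{i\gamma(0)+\kappa q_3(0)}\int e^{\kappa x_3}F(\eta)\,dx+o(1)\ .
$$
Now $F(\eta)$ is radial and compactly supported, and $\eta=\frac{e^{-\kappa|x|}}{4\pi|x|}*F(\eta)$. So $\eta=A_0e^{-\kappa|x|}/|x|$ for $|x|>r_0$, and letting $x\to\infty$ along the third axis shows that the last integral equals $4\pi A_0$. Since $\eta>0$, we have $A_0>0$. Thus $\Lambda(a,\theta)\ne0$.
\end{proof}

\noindent{\it Proof of Theorems \ref{main} and \ref{generic}.} If \eqref{fall} fails, Lemma \ref{limit}(i) produces a limit motion with $|q|\le R-2r$ and $\osc(q;[0,T])^2\ge10r^2$. Since $3\pi<10$, this contradicts Lemma \ref{motion}.

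If \eqref{fall} fails for a sequence $(f_n,V_n)\to(f,V)$, then each of these equations has such a limit motion. By Lemma \ref{limit}(ii) so has $(f,V)$, and we reach the same contradiction.

It remains to see that admissible potentials are dense in the ball $\|V\|_\cV<M$. Take $V\in C_c^\infty$ in this ball. Its convolution with a narrow Gaussian is entire, is bounded by $M$ on $\R^3$, and is close to $V$ in $\cV$. Multiplying it by a cutoff equal to $1$ on a very large ball gives an admissible potential close to $V$. \qed

\medskip\noindent{\it Proof of Corollary \ref{well}.} Choose $e'\in(e,0)$ so close to $e$ that $\{U\le e'\}$ contains no other critical point. Let $B_{R_0}$ be a ball containing $\{U\le e'\}$; in the entire case we can keep the given ball. We have
$$
\Ve(q)=U(hq)+O(h)\ ,\qquad\nabla\Ve(q)=h\nabla U(hq)+O(h^2)\ .
$$
The constants in Lemma \ref{coord} are uniform in $h$. Put $Q=hq$ and $P=p/\sqrt\epsilon$. By Lemma \ref{coord}(ii), if $\delta$, $h$ and $\epsilon$ are small, then $|P|^2+U(Q)\le e'$ for all times. So Theorems \ref{main} and \ref{generic} apply with $r=r_0+1$, $R=R_0/h$, $T=1/(h\sqrt\epsilon)$ and a suitable $M=M(h)$.

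Use the time $t'=h\sqrt\epsilon\,t$, and let $\epsilon\le h^4$. By Lemma \ref{coord}(iii) and Gronwall's lemma, on any unit interval of $t'$ the pair $(Q,P)$ is $O(h)$-close to the solution of
$$
dQ/dt'=2P\ ,\qquad dP/dt'=-\nabla U(Q)
$$
with the same initial value $(Q_0,P_0)$. On the compact set $|P|^2+U(Q)\le e'$, the solutions of this system satisfy
$$
\osc(Q;[0,1])\ge c\,(|Q_0|+|P_0|)\ .
$$
Away from the origin this holds because there is no other equilibrium. Near the origin it follows by linearization, since $U''(0)$ is invertible. By \eqref{fall}, for large times the oscillation of $hq$ on these intervals is $O(h)$. Hence $|Q|+|P|\le C_*h$. \qed

\section{Proof of Theorem \ref{nek}}

We construct an almost invariant manifold by an iteration of the type introduced by Neishtadt \cite{Nei}, in the form due to MacKay which is analysed in \cite{KW}. Then we control the distance from it by Strichartz estimates, as in \cite{BM}. We work in the frame in which the potential is at rest. In this frame only the soliton is differentiated with respect to $q$, which is why $V$ needs no regularity.

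Put $\rho=\sqrt\epsilon$, and let $\fr$ denote any quantity of the form $C\exp(-c\rho^{-1/\alpha})$. We use the spaces $X_0=L^2\cap L^{6/5}$ and $X=H^2\cap W^{2,6/5}$ of $\R^2$ valued functions, and their complexifications.

\subsection{The almost invariant manifold}

If $\alpha=1$, let $f_\rho=f$. If $\alpha>1$, take a compactly supported Gevrey function on $\R$ which equals $f$ on a large interval $[0,s_1]$. Its Fourier transform is $O(e^{-c|\xi|^{1/\alpha}})$, and we define $f_\rho$ by truncating it to $|\xi|\le1/\rho$. In both cases $f_\rho$ is holomorphic within a distance $\sigma=c\rho^{1-1/\alpha}$ of $[0,s_1]$, with five uniformly bounded derivatives. Moreover $f-f_\rho=O(\fr)$ in $C^5([0,s_1])$. The map $F_\rho(u)=f_\rho'(u\cdot u)u$ is holomorphic from the ball of radius $c\sigma$ around $\eta$ in $X$ to $X_0$.

\begin{lemma}\label{holo}
The equation with $F_\rho$ in place of $F$ has a family of solitons $\eta^\rho_\zeta=T_\vartheta(e^{ip\cdot x}\eta^\rho_\lambda)$ which extends holomorphically, with values in $X$ and with bounded first derivatives, to $|\im\vartheta|,|b|<c\sigma$. For real $\zeta$ it differs from $\eta_\zeta$ by $O(\fr)$, together with its first two derivatives.
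\end{lemma}

\begin{proof}
Let $e_k$ be the four functions $i\eta$ and $\partial_j\eta$, which span $\ker K_0''(\eta)$. Consider the following system for $(u,\ell)\in X\times\C^4$:
$$
-\Delta u+\lambda'u-Jp'\cdot\nabla u-F_\rho(u)=\sum_k\ell_ke_k\ ,\qquad\langle u-\eta,e_k\rangle=y_k\ .
$$
For $(\lambda',p',y)=(\lambda_0,0,0)$, the pair $(\eta,0)$ solves it up to $O(\fr)$. The linearization is invertible by the Fredholm alternative. The contraction principle gives a locally unique solution $u=\mathcal U(\lambda',p',y)$, holomorphic and with bounded derivative on a polydisc of radius $c\sigma$. For real $\lambda$, uniqueness shows that $\eta_\lambda^\rho=\mathcal U(\lambda,0,0)$ is real and radial, and that $\ell=0$. Also $\eta^\rho_\lambda=\eta_\lambda+O(\fr)$.

For real $\zeta$, the function $\eta_\zeta^\rho$ is continuous in $\zeta$ and solves the first equation with $\ell=0$, $\lambda'=\lambda+|p|^2$ and $p'=2p$. So, for small $\vartheta$ and $b$,
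$$
\eta^\rho_\zeta=\mathcal U(\lambda+|p|^2,2p,y(\zeta))\ .
$$
By parity $y=0$ for $\vartheta=0$. Moreover $\partial_\gamma y_k=\langle\mathcal U,Je_k\rangle$ and $\partial_{q_j}y_k=\langle\mathcal U,\partial_je_k\rangle$. These are differential equations with bounded holomorphic right hand side, so $y(\zeta)$ is holomorphic for $|\vartheta|,|b|<c\sigma$. Real translations $T_\vartheta$ give the whole domain. The bound on the derivatives of $\eta^\rho_\zeta-\eta_\zeta$ follows by interpolation, since the third derivatives are $O(\sigma^{-2})$.
\end{proof}

\begin{lemma}\label{slow}
Fix $L>0$. For small $\epsilon$ there are smooth maps $\Psi=\eta_\zeta+w$ and $Y$, defined for real $\zeta$ with $|b|\le L\rho$, such that
$$
\|D^kw\|_X\le C\epsilon\rho^{-k}\quad(k\le2)\ ,\qquad|Y|\le C\rho\ ,\qquad\|\cR\|_{X_0}+\|D\cR\|_{X_0}\le\fr\ ,
$$
where $\cR=J\nabla K(\Psi)-D\Psi\,Y$. If $V$ is central, $\Psi$ is equivariant under rotations.
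\end{lemma}

\begin{proof}
Let $\mathcal X$ be the vector field $J\nabla K$ with $F_\rho$ in place of $F$. For $1\le\varkappa\le3$ let
$$
\cD_\varkappa=\{|\im\vartheta|<\varkappa c\sigma\ ,\ |b|<\varkappa L\rho\}\ .
$$
For $\zeta\in\cD_3$ and $g\in X_0$, consider the equations for $(w,y)\in X\times\C^8$
\begin{equation}\label{step}
\mathcal X(\eta^\rho_\zeta+w)-D\eta^\rho_\zeta(Y^0+y)=g\ ,\qquad\Omega(\partial_j\eta^\rho_\zeta,w)=0\ .
\end{equation}
At $(w,y)=0$ the left hand side is $\epsilon JV\eta^\rho_\zeta=O(\epsilon)$. Up to a real translation, the linearization is close to the operator
$$
(w,y)\mapsto\bigl(JK_0''(\eta)w-D\eta_\zeta\,y\ ,\ \Omega(\partial_j\eta_\zeta,w)\bigr)\ ,\qquad\vartheta=b=0\ .
$$
This operator is Fredholm of index zero. For $(w,y)$ in its kernel, $\langle K_0''(\eta)w,w\rangle=\Omega(D\eta_\zeta\,y,w)=0$, so $w=0$ by coercivity, and then $y=0$. It is therefore invertible. For $\|g\|\le c\sigma$, system \eqref{step} thus has a unique small solution. This solution is holomorphic in $(\zeta,g)$, Lipschitz in $g$, and of size $O(\epsilon+\|g\|)$.

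Set $w_0=y_0=0$, and let $(w_{k+1},y_{k+1})$ be the solution with $g=g_k:=Dw_k(Y^0+y_k)$. Let $\varepsilon_k$ be the supremum of $\|w_{k+1}-w_k\|_X+|y_{k+1}-y_k|$ on $\cD_{3-k\delta}$, so that $\varepsilon_0\le C\epsilon$. We have
$$
g_k-g_{k-1}=D(w_k-w_{k-1})(Y^0+y_k)+Dw_{k-1}(y_k-y_{k-1})\ .
$$
Suppose inductively that $\|w_j\|_X+|y_j|\le2\varepsilon_0$ for $j\le k$. Then the $\vartheta$ components of $Y^0+y_k$ are $O(\rho)$ and the $b$ components are $O(\rho^2)$. Cauchy's inequalities give
$$
\varepsilon_k\le C\sup\|g_k-g_{k-1}\|\le C_2\frac{\rho}{\sigma\delta}\,\varepsilon_{k-1}\ .
$$
With $\delta=2C_2\rho/\sigma$ we get $\varepsilon_k\le2^{-k}\varepsilon_0$ and $\|g_k\|\le C\epsilon$, which closes the induction.

We stop at $n=\lfloor1/\delta\rfloor\ge c\rho^{-1/\alpha}$, and take $\Psi=\eta^\rho_\zeta+w_n$ and $Y=Y^0+y_n$. Then $\mathcal X(\Psi)-D\Psi\,Y=g_{n-1}-g_n=O(\fr)$ on $\cD_2$. The estimates follow from Cauchy's inequalities, Lemma \ref{holo} and $F-F_\rho=O(\fr)$. Reality and equivariance follow from uniqueness in \eqref{step}.
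\end{proof}

\subsection{Dispersion and conclusion}

Take $L$ larger than the constant in Lemma \ref{coord}(i) plus one, and denote by $\zeta^0(t)$ the parameters given by that lemma. The functions $\zeta\mapsto\Omega(\partial_j\Psi,e^{-i\lambda_0t}\psi-\Psi)$ are $O(\epsilon)$ at $\zeta^0$. On the ball $|\zeta-\zeta^0|\le\rho$, their Jacobian is within $O(\rho)$ of a fixed invertible matrix. So they have a unique zero $\zeta(t)$ in this ball, and $|\zeta-\zeta^0|\le C\epsilon$. This yields the decomposition of Section \ref{s.lemmas}, with $\|\phi\|_{H^1}\le C\rho$. By \eqref{mod} and \eqref{Q},
\begin{equation}\label{beta}
|\beta|\le C(\fr+\|\phi\|_{L^6}^2)\ .
\end{equation}
By \eqref{phi}, the function $Z=T_{-\vartheta}\phi$ solves
\begin{equation}\label{Z}
\dot Z=(\dot q\cdot\nabla+\dot\gamma J)Z+JK_0''(\eta)Z+G\ ,\qquad\|G\|_{L^{6/5}}\le C(\rho\|Z\|_{L^6}+\fr)\ .
\end{equation}
Here we used \eqref{Q}, \eqref{beta} and the bound $\|\epsilon V\|_{L^{3/2}}+\|\Psi-T_\vartheta\eta\|_{L^{3/2}}\le C\rho$.

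Let $P_0$ be the spectral projection on the generalized kernel of $JK_0''(\eta)$. This kernel is spanned by the $\partial_j\eta_\zeta$ at $\vartheta=b=0$ \cite{Wei}, and $P_0$ is the symplectic projection. These vectors are $O(\rho)$-close to $T_{-\vartheta}\partial_j\Psi$ in $L^{6/5}$, so $\|P_0Z\|_{L^6}\le C\rho\|Z\|_{L^6}$.

We use the following result of Beceanu \cite[Corollary 1.8]{Bec}. Under (H4), if $\sup(|\dot q|+|\dot\gamma|)$ is small enough, every solution of the linear equation in \eqref{Z} satisfies
$$
\|Z\|_{L^2_tL^6_x}\le C\bigl(\|Z(t_0)\|_{L^2}+\|G\|_{L^1_tL^2_x+L^2_tL^{6/5}_x}+\|P_0Z\|_{L^2_tL^6_x}\bigr)\ .
$$
Apply it to $Z$ multiplied by a cutoff in time, equal to $1$ on $[-T,T]$ and supported in $[-T-1,T+1]$. The derivative of the cutoff adds a source which is $O(\rho)$ in $L^1_tL^2_x$. The terms proportional to $\rho\|Z\|_{L^6}$ are absorbed in the left hand side. For $T\ge1$ we obtain
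$$
\int_{-T}^T\|\phi\|_{L^6}^2\,dt\le C(\epsilon+\fr^2T)\ .
$$
Choose $T=\exp(c\rho^{-1/\alpha})$ with $c$ so small that $\fr T\le\epsilon^2$. Then \eqref{beta} gives $\int_{-T}^T|\beta|\,dt\le C\epsilon$.

Put $\varpi(Y_1,Y_2)=\Omega(D\Psi\,Y_1,D\Psi\,Y_2)$. By the definition of $\cR$, $d(K\circ\Psi)=\varpi(Y,\cdot)+O(\fr)$. Hence
$$
\frac d{dt}K(\Psi(\zeta))=\varpi(Y,\beta)+O(\fr)=O(\rho|\beta|+\fr)\ ,
$$
and $K(\Psi(\zeta))$ varies by $O(\epsilon^{3/2})$ on $[-T,T]$. Since $\Psi(\zeta)=\eta_{\zeta^0}+O(\epsilon)$ and $\nabla K(\eta_{\zeta^0})=O(\rho)$, formula \eqref{Keta} gives
$$
K(\Psi(\zeta))=K_0(\eta_{\lambda^0})+m_0E+O(\epsilon^{3/2})\ .
$$
We saw in Section \ref{s.lemmas} that the first term varies by $O(\epsilon^{3/2})$. This proves the estimate for $E$.

Finally, let $V$ be central. For a unit vector $\mathbf n$, let $\xi$ be the vector field which rotates $(q,p)$ around $\mathbf n$, and put $\mathcal M=\frac12\Omega(\Psi,D\Psi\,\xi)$. The form $\frac12\Omega(\Psi,d\Psi)$ is rotation invariant and has differential $\varpi$, so $d\mathcal M=\varpi(\cdot,\xi)$. The function $K\circ\Psi$ is also invariant, so $\varpi(Y,\xi)=O(\fr|\xi|)$. It follows that
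$$
|\dot{\mathcal M}|\le C(\fr+|\beta|)(1+|q|)\ .
$$
The invariance of $\Omega(\eta_\zeta,w)$ gives $\Omega(\eta_\zeta,Dw\,\xi)=\Omega(w,D\eta_\zeta\,\xi)$. Therefore
\begin{align*}
\mathcal M&=-m(\lambda)\,\mathbf n\cdot(q\wedge p)+\Omega(w,D\eta_\zeta\,\xi)+\tfrac12\Omega(w,Dw\,\xi)\\
&=-m_0\,\mathbf n\cdot(q\wedge p)+O\bigl(\epsilon(1+|q|)\bigr)\ .
\end{align*}
Integrating the bound on $\dot{\mathcal M}$ and using $|\zeta-\zeta^0|\le C\epsilon$ concludes the proof. \qed

\begin{thebibliography}{99}
\bibitem{BFS} D. Bambusi, A. Fus\`e, M. Sansottera, \emph{Exponential stability in the perturbed central force problem}, arXiv:1705.00576.
\bibitem{BM} D. Bambusi, A. Maspero, \emph{Freezing of energy of a soliton in an external potential}, Comm. Math. Phys. 344 (2016), 155--191.
\bibitem{Bec} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011), 417--477; numbering as in arXiv:0909.4029.
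\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{FGJS} J. Fr\"ohlich, S. Gustafson, B. L. G. Jonsson, I. M. Sigal, \emph{Solitary wave dynamics in an external potential}, Comm. Math. Phys. 250 (2004), 613--642.
\bibitem{GS} Z. Gang, I. M. Sigal, \emph{Relaxation of solitons in nonlinear Schr\"odinger equations with potential}, Adv. Math. 216 (2007), 443--490.
\bibitem{Gar} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.
\bibitem{Goe} G. H. Goedecke, \emph{Classically radiationless motions and possible implications for quantum theory}, Phys. Rev. 135 (1964), B281--B288.
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{KK} A. Komech, A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field}, Arch. Ration. Mech. Anal. 185 (2007), 105--142.
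\bibitem{KSK} A. Komech, H. Spohn, M. Kunze, \emph{Long-time asymptotics for a classical particle interacting with a scalar wave field}, Comm. Partial Differential Equations 22 (1997), 307--335.
\bibitem{KW} K. U. Kristiansen, C. Wulff, \emph{Exponential estimates of symplectic slow manifolds}, arXiv:1208.4219.
\bibitem{Kwo} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Ration. Mech. Anal. 105 (1989), 243--266.
\bibitem{Nei} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984), 133--139.
\bibitem{SU} J. Sylvester, G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987), 153--169.
\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007), 1--53.
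\bibitem{Wei} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985), 472--491.
\end{thebibliography}

\end{document}
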